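\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\hm}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A two-phase estimate for caloric measure]{A two-sided square function estimate for the two-phase problem for caloric measure in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hm^\pm$ be the caloric measures of two arbitrary disjoint open subsets of $\R^{n+1}$, $n\ge2$. We prove that, at $\hm^+$-almost every point of $\supp\hm^-$, the logarithm of the ratio of the two measures of a cylinder of radius $r$ is comparable to a square function measuring non-flatness at the scales above $r$, up to an additive constant and a bounded change of radius. No regularity, capacity condition or absolute continuity is assumed. The two sets may also carry different divergence form operators, at the price of a term quadratic in the oscillation of the coefficients. We deduce the following.
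\begin{enumerate}
\item The measures are mutually absolutely continuous exactly where the square function is finite. There they have flat tangent measures and positive, finite $(n+1)$-densities.
\item The distance from the local dimension of $\hm^+$ to $n+1$ is at most a constant times the gap between the local dimensions of $\hm^-$ and $\hm^+$.
\item Tsirelson's theorem on triple points holds for caloric measure with a power rate.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two-phase problem asks what a relation between the harmonic, or caloric, measures $\hm^\pm$ of two disjoint open sets $\Omega^\pm$ forces on their common boundary. The relation usually assumed is mutual absolute continuity. Here we assume none, and determine the rate at which the two measures separate.

For harmonic measure, the case of simply connected planar domains is due to Bishop, Carleson, Garnett and Jones \cite{BCGJ}. In higher dimensions, Kenig, Preiss and Toro \cite{KPT} obtained flat blow-ups and codimension one for NTA domains. Azzam, Mourgoglou, Tolsa and Volberg \cite{AMT,AMTV} proved rectifiability in general domains. Versions under $A_\infty$ or VMO hypotheses are in \cite{AMT2,PT}. Flat blow-ups were obtained for one operator with VMO coefficients in \cite{AM}, and for two different operators on complementary NTA domains by Goering and Skorobogatova \cite{GS}. The Alt--Caffarelli--Friedman formula and its refinements (see \cite{FTV}) bound the \emph{product} of the two measures of a ball. Our concern is their \emph{quotient}.

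The parabolic problem in rough domains was studied by Mourgoglou and Puliatti \cite{MP}. Their first main theorem says that, if the caloric measures are mutually absolutely continuous on $E$, then almost all tangent measures on $E$ are flat and $\hm^\pm|_E$ has parabolic dimension $n+1$. It requires the domains to be quasi-regular for the heat equation and regular for its adjoint, $E$ to lie in the relative interior of the adjoint parabolic boundaries, and a joint capacity porosity condition. More recently, square functions have been used to characterize absolute continuity for one caloric measure on a graph \cite{BEFS}, and parabolic rectifiability \cite{BGHH}.

We write $\|(x,t)\|=\max(|x|,|t|^{1/2})$ and $C_r(\xi)=\{z:\|z-\xi\|<r\}$. A function $\ell(x,t)=e\cdot x-s$ with $|e|=1$ is \emph{admissible}, its zero set is an \emph{admissible plane}, and $\ell^\pm=\max(\pm\ell,0)$. Let
\[
L^\pm=\dv(A^\pm\nabla)-\partial_t,\qquad A^\pm(x,t) v\cdot v\ge\Lambda^{-1}|v|^2,\quad |A^\pm|\le\Lambda,
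\]
where $A^+$ and $A^-$ are real, measurable and unrelated to each other. Let $\Omega^\pm\subset\R^{n+1}$, $n\ge2$, be disjoint open sets. Let $\hm^\pm$ be the parabolic measure of $L^\pm$ in $\Omega^\pm$ with pole $p^\pm\in\Omega^\pm$, and $u^\pm=G_{\Omega^\pm}(p^\pm,\cdot)$ the Green function extended by zero. For $\xi\in\supp\hm^+\cap\supp\hm^-$ put
\begin{align*}
\ve(\xi,r)&=\inf_{a^\pm\ge0,\ \ell(\xi)=0}\ \sum_\pm\frac1r\Big(\fint_{C_r(\xi)}|a^\pm u^\pm-\ell^\pm|^2\Big)^{1/2},\\
\beta^\pm(\xi,r)&=\inf_P\frac1r\Big(\fint_{C_r(\xi)}\dist(z,P)^2\,d\hm^\pm(z)\Big)^{1/2},\qquad
D^\pm(\xi,r)=\log^+\frac{\hm^\pm(C_{2r}(\xi))}{2^{n+2}\,\hm^\pm(C_r(\xi))},\\
\osc(\xi,r)&=\sum_\pm\Big(\fint_{C_r(\xi)}\Big|A^\pm-\fint_{C_r(\xi)}A^\pm\Big|^{n+2}\Big)^{1/(n+2)},
\end{align*}
where $\ell$ and $P$ are admissible. The doubling defects $D^\pm$ vanish when $\ve$ and $\osc$ are small at slightly larger radii. Finally, set
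\[
J(\xi,r)=\int_r^1\big(\ve^2+(\beta^+)^2+(\beta^-)^2+D^++D^-\big)(\xi,s)\,\frac{ds}s,
\qquad \mathcal O(\xi,r)=\int_r^1\osc(\xi,s)^2\,\frac{ds}s .
\]
For the heat equation, $\mathcal O=0$.

\begin{main}\label{T1}
There are $C,M>1$, depending only on $n$ and $\Lambda$, with the following property. For $\hm^+$-a.e.\ $\xi\in\supp\hm^-$ there is $C_\xi<\infty$ such that, for $0<r<1/M$,
\begin{align}
J(\xi,Mr)&\le C\log\frac{\hm^+(C_{Mr}(\xi))}{\hm^-(C_r(\xi))}+C\,\mathcal O(\xi,r)+C_\xi,\label{main1}\\
\Big|\log\frac{\hm^\pm(C_{Mr}(\xi))}{r^{n+1}}\Big|&\le C\,J(\xi,r)+C\,\mathcal O(\xi,r)+C_\xi.\label{main2}
\end{align}
\end{main}

Subtracting the two cases of \eqref{main2} bounds the logarithm of the ratio by $J$. Thus \eqref{main1} can be reversed, and its form is optimal up to constants. The term $\mathcal O$ cannot be dropped (Remark \ref{Rosc}). When the ratio stays bounded we obtain the result of \cite{MP} without its hypotheses on the domains, together with a converse.

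\begin{main}\label{T2}
Let $F$ be a Borel set with $\mathcal O(\xi,0)<\infty$ for $(\hm^++\hm^-)$-a.e.\ $\xi\in F$. Let $G$ be the set of $\xi\in F\cap\supp\hm^+\cap\supp\hm^-$ such that
\[
\int_0^1\big(\ve^2+(\beta^+)^2+(\beta^-)^2\big)(\xi,s)\,\frac{ds}s<\infty .
\]
Then $\hm^+$ and $\hm^-$ are mutually absolutely continuous on $G$ and mutually singular on $F\setminus G$. At almost every $\xi\in G$,
\[
0<\liminf_{r\to0}\frac{\hm^\pm(C_r(\xi))}{r^{n+1}}\le\limsup_{r\to0}\frac{\hm^\pm(C_r(\xi))}{r^{n+1}}<\infty,
\]
and every tangent measure of $\hm^\pm$ at $\xi$ is a multiple of surface measure on an admissible plane through the origin.
\end{main}

According to \cite[Theorem 1.1]{BGHH}, a finite measure with positive finite upper $(n+1)$-density and finite Jones square function almost everywhere is carried by countably many regular $\mathrm{Lip}(1,1/2)$ graphs. Theorem \ref{T2} verifies these hypotheses for $\hm^\pm|_G$. That preprint only sketches one of its steps, so we leave this consequence out of the statement. Nothing below depends on it.

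The next two theorems apply to mutually singular measures. Put $\dim^\pm(\xi,r)=\log\hm^\pm(C_r(\xi))/\log r$.

\begin{main}\label{T3}
For $\hm^+$-a.e.\ $\xi$ such that $\osc(\xi,r)\to0$ as $r\to0$, we have
\[
|\dim^+(\xi,r)-(n+1)|\le C\big(\dim^-(\xi,r)-\dim^+(\xi,r)\big)+o(1),\qquad C=C(n,\Lambda).
\]
In particular, at almost every such point where $\hm^+$ and $\hm^-$ have the same local dimension, that dimension is $n+1$.
\end{main}

\begin{main}\label{T4}
Let $\hm^1,\hm^2,\hm^3$ be the parabolic measures of three disjoint open sets, for three operators as above with parabolic VMO coefficients. There is $c=c(n,\Lambda)>0$ such that, for $\hm^1$-a.e.\ $\xi$ and all small $r$,
\[
\hm^2(C_r(\xi))\,\hm^3(C_r(\xi))\le r^c\,\hm^1(C_r(\xi))^2 .
\]
\end{main}

This quantifies the second main theorem of \cite{MP}, a caloric version of Tsirelson's theorem \cite{Ts}, and removes its hypotheses on the sets.

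\subsection*{Discussion of the proofs}
We follow a point chosen according to $\hm^+$ down a random grid, as in \cite{NTV}. The logarithm of the ratio of the measures dominates the sum of the squared Hellinger distances between their conditional distributions. This is the mechanism behind the criterion of Kakutani and Kabanov--Liptser--Shiryaev \cite{KLS}.

Section \ref{S3} shows that flatness improves from one scale to the next, with an error \emph{linear} in a Hellinger distance. Improvement of flatness for exact solutions of two-operator problems appears in \cite{CDS,KS}. To admit a measure as error term, we combine Minty's monotonicity trick with a parabolic form of the coercivity used by Br\'ezis and Evans \cite{BE} for the Bellman equation.

Section \ref{S4} shows that a non-flat scale becomes flat with a definite probability. This quantifies Preiss' principle on tangents of tangents \cite{Pr}, and uses a touching argument as in \cite{GS}. Since no capacity condition is available, the Green functions may be much larger than their measures suggest. Sections \ref{S5} and \ref{S6} show that this happens at few scales. Section \ref{S6} also controls the densities by the square function, in the spirit of \cite{ATT}. Neither singular integrals nor the Alt--Caffarelli--Friedman formula are used.

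\section{Preliminaries and notation}\label{S2}

A \emph{pair} in an open set consists of functions $u^\pm\ge0$ with $u^\pm,\nabla u^\pm\in L^2_{\rm loc}$, such that $u^+u^-=0$ a.e.\ and the distributions $\hm^\pm:=L^\pm u^\pm$ are non-negative measures. We prove Theorem \ref{T1} for every pair.

This covers the Green functions. Let $\Phi$ be the fundamental solution of $L$ \cite{Ar}, and run the associated diffusion backwards in time from $p\in\Omega$. By definition, $\hm$ is its exit distribution from $\Omega$, restricted to finite exit times. For the heat equation this is the usual caloric measure on the finite boundary \cite{Do}. By the strong Markov property, the occupation density before the exit is
\[
u=\Phi(p,\cdot)-\int\Phi(z,\cdot)\,d\hm(z).
\]
Hence $0\le u\le\Phi(p,\cdot)$, $u=0$ a.e.\ outside $\Omega$, and $L^*u=\hm$ away from $p$. There $u$ is a solution minus a locally bounded potential, so $\nabla u\in L^2_{\rm loc}$. Reversing time and transposing $A^\pm$ changes nothing in the theorems, and makes $(u^+,u^-)$ a pair away from the poles. The poles carry no $\hm^+$ measure.

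The statement is local. After a translation and a dilation, we assume that the pair is defined on a very large cylinder, and consider $\xi\in C_1(0)\cap\supp\hm^+\cap\supp\hm^-$. Any bounded range of scales only affects $C_\xi$.

We use the De Giorgi--Nash--Moser theory \cite{Li}. If $u\ge0$ and $\hm=Lu\ge0$ in $C_r$, then for $1/2\le s<1$,
\begin{equation}\label{sub}
\sup_{C_{sr}}u+r\Big(\fint_{C_{sr}}|\nabla u|^2\Big)^{1/2}+r^{-n}\hm(C_{sr})\le C_s\fint_{C_r}u .
\end{equation}
By \eqref{sub} and the Aubin--Lions--Simon lemma \cite{Si}, a sequence of pairs bounded in $L^2_{\rm loc}$ has a subsequence converging in $L^2_{\rm loc}$. If the coefficients converge in $L^2_{\rm loc}$, then the limit is a pair and the measures converge weakly.

A pair $(U^+,U^-)$ is \emph{balanced} if its coefficients are constant and its two measures are equal. In that case $U=U^+-U^-$ solves $\partial_tU=\dv(A\nabla U)$, with $A=A^+$ on $\{U>0\}$ and $A=A^-$ elsewhere. So $U$ is locally H\"older continuous, and Harnack's inequality applies to $U$ plus a constant. The common measure vanishes on $\{U\ne0\}$.

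The differentiation theorems for Radon measures hold with cylinders, by \cite{It}.

\subsection*{Scales and cubes}
Let $K=2000n^{3/2}$ and $r_j=\theta^j$. Here $1/\theta$ is a large integer depending on $n,\Lambda$, fixed in Lemma \ref{improve}; in particular $\theta\le1/(100K)$. Implicit constants, and thresholds for being ``small'', depend only on $n,\Lambda,\theta$ unless stated otherwise.

A \emph{cube of generation $j$} is any translate of $[0,s_j)^n\times[0,s_j^2)$, where $s_j=1000nr_j$. Its diameter is less than $Kr_j$, and it splits into $\theta^{-n-2}$ children. If $\hm^+(Q)>0$ and $Q'$ is a descendant of $Q$, write
\[
p(Q')=\hm^+(Q')/\hm^+(Q),\qquad q(Q')=\hm^-(Q')/\hm^-(Q),
\]
with $q=p$ if $\hm^-(Q)=0$. Summing over the descendants $i$ generations below $Q$, put
\[
h_i(Q)^2=\sum_{Q'}\big(\sqrt{p(Q')}-\sqrt{q(Q')}\big)^2,\qquad \delta(Q)^2=\sum_{i\ge1}8^{-i}h_i(Q)^2\le1 .
\]
Let $\delta_j(\xi)$ be the infimum of $\delta(Q)$ over the cubes of generation $j$ that contain $C_{r_j}(\xi)$.

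For any point $\xi$, let $W_j(\xi)=C_{4Kr_j}(\xi)$, $\osc_j(\xi)=\osc(\xi,4Kr_j)$ and
\[
\ve_j(\xi)=\min\Big\{1,\ \osc_j(\xi)+\min_{a^\pm,\ell}\sum_\pm\frac1{r_j}\Big(\fint_{W_j(\xi)}|a^\pm u^\pm-\ell^\pm|^2\Big)^{1/2}\Big\}.
\]
The inner minimum is over $a^\pm\ge0$ and admissible $\ell$ with $|\ell(\xi)|\le r_j/2$. The function $\ve_j$ is upper semicontinuous. Choose minimizers in a Borel way, let $P_j(\xi)=\{\ell=0\}$, and set
\[
o_j=\frac{\dist(\xi,P_j(\xi))}{r_j},\quad
b_j=\sum_\pm\fint_{C_{r_j}(\xi)}\frac{\dist(\cdot,P_j(\xi))^2}{r_j^2}\,d\hm^\pm,\quad
d_j^\pm=\log\frac{\hm^\pm(C_{r_j}(\xi))}{\hm^\pm(C_{r_{j+1}}(\xi))}.
\]
We omit $\xi$ when it is fixed.

When $\ve_j(\xi)$ is small, \emph{normalizing at $(\xi,j)$} means translating, dilating and multiplying $u^\pm$ by constants so that $\xi=0$, $r_j=1$ and $a^\pm=1$. We then write $P=P_j$ and $\sigma=\mathcal H^{n-1}\times dt$ on $P$. We let $A_0^\pm$ be the average of $A^\pm$ on $W_j$, $L_0^\pm$ the corresponding operator, and $\lambda^\pm=A_0^\pm e\cdot e$. Thus $L_0^\pm\ell^\pm=\lambda^\pm\sigma$.

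\section{PDE estimates at flat scales}\label{S3}

\begin{lemma}\label{flat}
Suppose that $\ve=\ve_j(\xi)$ is small, and normalize at $(\xi,j)$. Then $u^\pm\lesssim1$ on $C_{3K}$, $\hm^\pm(C_{3K})\lesssim1$, and the following hold.
\begin{enumerate}
\item[(a)] For $\vp\in C_c^\infty(C_{3K})$, $|\int\vp\,d\hm^\pm-\lambda^\pm\int\vp\,d\sigma|\lesssim\ve\|\vp\|_{C^2}$. In particular, $\hm^\pm(C_\rho)\approx1$ if $\theta^4\le\rho\le2K$ and $\dist(0,P)\le3\rho/4$.
\item[(b)] If $\theta^4\le\rho\le1$ and $\dist(0,P)\ge2\rho$, then $\min_\pm\hm^\pm(C_{\rho/2})\lesssim\ve^8$.
\item[(c)] Let $\|\xi'\|\le K$ and $j\le i\le j+2$, and suppose that $\ve'=\ve_i(\xi')$ is small. Then $a^\pm$, $A_0^\pm$ and the coefficients of $\ell$ at $(\xi',i)$ differ from those at $(\xi,j)$ by $O(\ve+\ve')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bounds come from \eqref{sub}. By \eqref{sub} and H\"older's inequality,
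\begin{equation}\label{freeze}
|\langle\hm^\pm-L_0^\pm u^\pm,\vp\rangle|\lesssim\osc_j\|\nabla\vp\|_{L^{2(n+2)/n}},
\end{equation}
and (a) follows.

For (b), suppose that $\ell\ge\rho$ on $C_\rho$. Then $\{u^->0\}\cap C_\rho\subset\{u^+=0\}\cap C_\rho$ has measure $O(\ve^2)$. So each application of \eqref{sub} gains a factor $\ve^2$ in $\sup u^-$, on a slightly smaller cylinder. Four applications, and one more to bound $\hm^-$, give the claim. The case $\ell\le-\rho$ is symmetric.

For (c), let $\alpha^\pm=1/a'^\pm$. In $L^2(C_{r_i}(\xi'))$ we have $\|\ell^\pm-\alpha^\pm\ell'^\pm\|\lesssim\ve+\alpha^\pm\ve'$ and $\|\ell'^\pm\|\approx1$. Hence $\alpha^\pm\lesssim1$, and
\[
\|\ell-\alpha^+\ell'^++\alpha^-\ell'^-\|\lesssim\ve+\ve'.
\]
Each side of $\{\ell'=0\}$ contains a cylinder of size $\approx1$ inside $C_{r_i}(\xi')$. Therefore both affine functions $\ell-\alpha^\pm\ell'$ have coefficients $O(\ve+\ve')$. Since $|\nabla\ell|=|\nabla\ell'|=1$, we get $\alpha^\pm=1+O(\ve+\ve')$. The claim about $A_0^\pm$ is immediate.
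\end{proof}

Two consequences of (c) are
\begin{gather}
o_j\le\theta o_{j+1}+C(\ve_j+\ve_{j+1}),\qquad\text{so that}\qquad\sum_{j\le k}o_j^2\lesssim1+\sum_{j\le k}\ve_j^2,\label{offset}\\
\ve_j(z)\lesssim\ve_{j-1}(\xi)+\ve_{j+1}(\xi)\qquad\text{if }\|z-\xi\|\le r_j/4.\label{robust}
\end{gather}
Both are trivial unless the $\ve$'s on the right are small. For \eqref{robust}, note that in that case $P_{j-1}(\xi)$ passes within $r_j/4$ of $\xi$, so it is a competitor at $(z,j)$.

For a distribution $T$ on a cylinder, let $\|T\|_*$ be the supremum of $\langle T,\vp\rangle$ over test functions with $\|D_x^2\vp\|_2+\|\partial_t\vp\|_2\le1$. By the parabolic Sobolev inequality, such functions satisfy $\|\nabla\vp\|_{2(n+2)/n}\lesssim1$.

\begin{lemma}\label{hell}
Suppose that $\ve_j(\xi)$ is small, and normalize. Let $Q\supset C_1$ be a cube of generation $j$, and $c=\hm^+(Q)/\hm^-(Q)$. Then $c\approx1$, and $\|\hm^+-c\hm^-\|_*\lesssim\delta(Q)$ on $C_1$.
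\end{lemma}

\begin{proof}
Lemma \ref{flat} gives $\hm^\pm(Q)\approx1$. Let $\vp$ be as above and $\zeta=\hm^+/\hm^+(Q)-\hm^-/\hm^-(Q)$. Let $\vp_i$ be the function equal to the Lebesgue average of $\vp$ on each descendant $Q'$ lying $i$ generations below $Q$. Since $\zeta(Q)=0$,
\[
\int\vp\,d\zeta=\sum_{i\ge1}\int(\vp_i-\vp_{i-1})\,d\zeta .
\]
By Cauchy--Schwarz, the square of the $i$-th term is at most $2h_i(Q)^2\sum_{Q'}(p+q)|\vp_i-\vp_{i-1}|^2$.

Put $\rho=\theta^i$ and $s=2(n+2)/n$. By \eqref{sub}, $p+q\lesssim\rho^n$ on each $Q'$. By Poincar\'e's inequality, $|\vp_i-\vp_{i-1}|$ is at most a constant times the average of $\rho|\nabla\vp|+\rho^2|\partial_t\vp|$ over the parent of $Q'$. H\"older's inequality with the weights $p+q$ now gives
\[
\sum_{Q'}(p+q)|\vp_i-\vp_{i-1}|^2\lesssim\rho^2\big(\rho^{-2}\|\nabla\vp\|_s^s\big)^{2/s}+\rho^2\|\partial_t\vp\|_2^2\lesssim\rho^{4/(n+2)} .
\]
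Thus $|\int\vp\,d\zeta|\lesssim\sum_i\theta^{2i/(n+2)}h_i(Q)\lesssim\delta(Q)$, provided $8\theta^{4/(n+2)}<1$.
\end{proof}

\begin{lemma}\label{improve}
There are $\theta$, $\ve_0$ and $C$, depending only on $n,\Lambda$, such that if $\ve_j\le\ve_0$ and $o_j\le\theta/4$, then
\[
\ve_{j+1}\le\tfrac12\ve_j+C(\delta_j+\osc_j).
\]
\end{lemma}

\begin{proof}
Fix a small $\theta$ and suppose that the statement fails. Since $o_j\le\theta/4$ implies $\ve_{j+1}\lesssim\ve_j$, there is a sequence of pairs with
\[
\ve:=\ve_j\to0,\qquad \delta_j+\osc_j=o(\ve),\qquad \ve_{j+1}>\ve/2 .
\]
Normalize, then rotate and translate by at most $\theta/4$ so that $\ell=x_n$. We work in $C_{1/2}$ and pass to subsequences freely.

\emph{Step 1: linearization.} By \eqref{freeze} and Lemma \ref{hell}, $\|L_0^+u^+-cL_0^-u^-\|_*=o(\ve)$ for some $c\approx1$. Testing with a fixed bump function shows that $\kappa:=\lambda^+/(c\lambda^-)=1+O(\ve)$. Put
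\[
f=(u^+-x_n^+)/\ve,\qquad g=(u^--\kappa x_n^-)/\ve .
\]
Along the sequence, $c^{\pm1}$, $\|f\|_2$ and $\|g\|_2$ are eventually bounded by a constant independent of $\theta$. The choice of $\kappa$ and the identity $u^+u^-=0$ give
\[
\|L_0^+f-cL_0^-g\|_*\to0,\qquad fg\le0 .
\]
Let $f\rightharpoonup F$ and $g\rightharpoonup G$ in $L^2$. From now on $c,A_0^\pm,L_0^\pm,\lambda^\pm$ denote their limits. Then $L_0^+F=cL_0^-G$ and $\lambda^+=c\lambda^-$. On compact subsets of $\{x_n<0\}$, $f$ is supported in $\{u^-=0\}$, whose measure tends to zero. So $F=0$ on $\{x_n<0\}$, and likewise $G=0$ on $\{x_n>0\}$.

\emph{Step 2: strong convergence.} Let $\eta\in C_c^\infty(C_{1/2})$, $\tilde f=\eta(f-F)$ and $\tilde g=\eta(g-G)$. The commutators of $L_0^\pm$ with $\eta$ have order at most one in $x$ and order zero in $t$. They are therefore compact from $L^2$ to the parabolic space $H^{-2}(\R^{n+1})$. Hence $(L_0^+-1)\tilde f-c(L_0^--1)\tilde g\to0$ in $H^{-2}$. Taking Fourier transforms,
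\[
\widehat{\tilde f}=\mathfrak m\,\widehat{\tilde g}+o(1)\ \text{ in }L^2,\qquad
\mathfrak m(v,\tau)=c\,\frac{1+A_0^-v\cdot v+i\tau}{1+A_0^+v\cdot v+i\tau}.
\]
The multiplier is bounded, and $\operatorname{Re}\mathfrak m\gtrsim1$. Since $FG=0$,
\[
\|\tilde g\|_2^2\lesssim\int\tilde f\tilde g+o(1)=\int\eta^2fg+o(1)\le o(1).
\]
So $g\to G$, and then $f\to F$, in $L^2_{\rm loc}$.

\emph{Step 3: regularity of the limit.} Put $w=F-G$, so that $L_0^+(w1_{x_n>0})+cL_0^-(w1_{x_n<0})=0$. We claim that, in $C_{1/8}$,
\begin{equation}\label{taylor}
w(z)=w_0+v\cdot x'+\alpha^+x_n^+-\alpha^-x_n^-+O(\|z\|^2),
\end{equation}
with coefficients and error bounded independently of $\theta$.

The equation is preserved by mollification in $(x',t)$, so it suffices to prove uniform bounds when $w$ is smooth in these variables. The terms with two $x_n$-derivatives add up to $\lambda^+\partial_n^2w$, so $\partial_nw\in L^2_{\rm loc}$. Adding a constant antisymmetric matrix to $A_0^\pm$ does not change $L_0^\pm$, and we do so to arrange that $A_0^\pm e_n=\lambda^\pm e_n$. The terms supported on $\{x_n=0\}$ then cancel, and the equation reads
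\[
\gamma(x_n)\partial_tw=\dv(B(x_n)\nabla w),\qquad
(\gamma,B)=\begin{cases}(1,A_0^+),&x_n>0,\\(c,cA_0^-),&x_n<0.\end{cases}
\]
The substitution $y_n=\int_0^{x_n}\gamma$ puts this in standard form, so the De Giorgi--Nash estimate applies. Iterating it on difference quotients in $(x',t)$, as in \cite[Section 5.3]{CC}, bounds all derivatives of $w$ in these variables. The equation then bounds $\partial_n(B\nabla w\cdot e_n)$, and hence $\partial_nw$. The same reasoning bounds $\partial_n\nabla_{x'}w$. So $\partial_n^2w$ is bounded on each side of the plane, which proves \eqref{taylor}.

\emph{Step 4: conclusion.} Let $\tilde\ell=x_n+\ve(w_0+v\cdot x')$. By Steps 2 and 3, the functions
\[
u^+-(1+\ve\alpha^+)\tilde\ell^+\qquad\text{and}\qquad u^--\kappa(1+\ve\alpha^-)\tilde\ell^-
\]
have quadratic mean at most $C_0\theta^2\ve+o(\ve)$ on $C_{5K\theta}$, with $C_0$ independent of $\theta$. The plane $\{\tilde\ell=0\}$ passes within $\theta/2$ of $\xi$, and $\osc_{j+1}=o(\ve)$. Thus $\ve_{j+1}\le C_0'\theta\ve+o(\ve)$, which is a contradiction for small $\theta$.
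\end{proof}

It remains to treat points that are far from their plane.

\begin{lemma}\label{exit}
If $\ve_0$ is small enough, then for every $A>0$ there is $\eta>0$ with the following property. If $\ve_j\le\ve_0$, $o_j\ge\theta/4$ and $\delta_j+\osc_j\le\eta$, then $d_j^++d_{j+1}^+\ge A$.
\end{lemma}

\begin{proof}
Take a normalized sequence of counterexamples with $\delta_j+\osc_j\to0$. By Lemma \ref{hell}, a subsequence of $(u^+,cu^-)$ converges to a balanced pair in $C_1$, where $c\approx1$. The limit $U$ has bounded H\"older norm on $C_{1/2}$, and lies within $O(\ve_0)$ of $\ell^+-c\ell^-$ in $L^2$. If $\ve_0$ is small, it follows that $U\ne0$ on $C_{\theta/8}$, where $|\ell|\ge\theta/8$. The limit measure therefore vanishes there. So $\hm^+(C_{\theta^2})\to0$ while $\hm^+(C_1)\gtrsim1$, a contradiction.
\end{proof}

We now fix $\ve_0$. The scale $j$ is \emph{good} for $\xi$ if $\ve_j(\xi)<\ve_0$, and \emph{bad} otherwise.

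\section{Blow-ups at non-flat scales}\label{S4}

\begin{lemma}\label{global}
Let $(U^+,U^-)$ be a balanced pair in $\R^{n+1}$ of polynomial growth, with $U^+\not\equiv0$ and $U^-\not\equiv0$. Then there are points $y_i$ and integers $l_i$ such that $r_{l_i}^{-1}U^\pm(y_i+(r_{l_i}x,r_{l_i}^2t))$ converge in $L^2(C_{5K})$ to $\alpha^\pm\ell^\pm$. Here $\alpha^\pm>0$, and $\ell$ is admissible with $\ell(0)=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a touching point.} If $U^+$ or $U^-$ vanishes on a time slice, then it vanishes at all later times, by the maximum principle. So $U(\cdot,t_0)$ takes both signs for some $t_0$. Choose $x_0$ and $\tau$ with $U>0$ on $\{x_0\}\times[t_0-\tau,t_0+\tau]$. Let $s$ be maximal such that $U>0$ on the ellipsoid
\[
\{\Psi_0>0\},\qquad \Psi_0=1-|x-x_0|^2/s^2-(t-t_0)^2/\tau^2 .
\]
Then $U$ vanishes at a point of its boundary with $x\ne x_0$. Take this point as the origin, with $\nabla\Psi_0(0)$ a positive multiple of $e_n$, and put $\Psi=\Psi_0-|x|^2-t^2$.

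For large $\gamma$, the function $e^{\gamma\Psi}$ is a subsolution of both operators in a small ball around $0$. The set $\{\Psi\ge0\}\setminus\{0\}$ lies in the ellipsoid, where $U^+$ is a positive solution and $U^-=0$. Comparing in the parts of the ball where $\Psi>0$ and $\Psi<0$ gives $U^+\ge c(e^{\gamma\Psi}-1)$ and $U^-\le C(1-e^{\gamma\Psi})^+$. In this proof, constants may depend on $U$. Thus, near $0$,
\[
U^+(z)\ge cx_n-C\|z\|^2,\qquad U^-(z)\le Cx_n^-+C\|z\|^2 .
\]

Since $U(0)=0$ and $U\ge-Cr$ on $C_r$, Harnack's inequality shows that the functions $r^{-1}U(rx,r^2t)$ are locally bounded in $\{t<0\}$, uniformly in small $r$. Let $V$ be a limit along $r\in\{r_l\}$. It defines a balanced pair in $\{t<0\}$, with measure $\mu$, and
\begin{equation}\label{V}
V\ge cx_n\ \text{ for }x_n>0,\qquad V^-\le Cx_n^-,\qquad V(0,t)\le C|t|^{1/2}.
\end{equation}
In particular $\mu$ vanishes on $\{x_n>0\}$.

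\emph{Step 2: a second blow-up.} After a linear change of the space variables preserving $\{x_n>0\}$, we may suppose that $L^-$ is the heat operator. The function $k=-x_n|t|^{-1-n/2}e^{-|x|^2/4|t|}$ solves the adjoint equation for $t<0$. Hence
\[
\frac d{dt}\int V^-k\,dx=-\int k\,d\mu
\]
as distributions in $t$. By \eqref{V}, $\int V^-k\,dx$ is bounded, and $k\ge0$ on $\supp\mu$. So $\int k\,d\mu<\infty$. This integral is invariant under blow-up. Therefore a blow-up $\tilde V$ of $V$ at $0$ has its measure $\tilde\mu$ supported on $\{x_n=0\}$. Moreover, $\tilde V$ satisfies \eqref{V} and is itself a blow-up of $U$.

Odd reflection and Liouville's theorem give $\tilde V^-=\alpha^-x_n^-$ with $\alpha^-\ge0$. If $\alpha^-=0$, then $\tilde\mu=0$ and $\tilde V$ is a non-negative solution. Harnack's inequality gives $\tilde V(e_n,-2)\le C\tilde V(0,t)\to0$ as $t\uparrow0$, contradicting \eqref{V}. So $\alpha^->0$. Then $\tilde V^+=0$ on $\{x_n<0\}$, and $\tilde\mu$ is a positive multiple of surface measure. For a suitable $\alpha^+>0$, the function $\tilde V^+-\alpha^+x_n^+$ solves the equation of $L^+$ in $\{t<0\}$ and vanishes for $x_n<0$. It is analytic in $x$, so it is zero.

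Undoing the linear change and moving the center sufficiently far down the time axis completes the proof.
\end{proof}

Put $N_j^\pm=\|u^\pm\|_{L^2(W_j(\xi))}$. These numbers are positive and non-increasing in $j$.

\begin{lemma}\label{renew}
For every $N>0$ there are an integer $m$ and $c>0$ with the following property. Let $I=j+m$, and suppose that
\[
N_{I-i}^\pm\le e^{Ni}N_I^\pm,\qquad \delta_{I-i}+\osc_{I-i}\le1/m,\qquad 0\le i\le m .
\]
Then there are $l\in[j+1,j+2m]$ and a cylinder $C_{r_l/4}(y)\subset C_{r_j}(\xi)$ such that $l$ is good for every point of this cylinder, and
\[
\hm^+(C_{r_l/8}(y))\ge c\,\hm^+(C_{Kr_j}(\xi)).
\]
\end{lemma}

\begin{proof}
Rescale so that $\xi=0$, $r_I=1$ and $N_I^\pm=1$. By \eqref{sub}, $\hm^+(C_{Kr_j})\le C(m,N)$. It therefore suffices to prove the lemma with the last inequality replaced by $\hm^+(C_{r_l/8}(y))\ge1/m$. Suppose that this fails for every $m$.

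A subsequence of the counterexamples converges to a pair $(U^+,U^-)$ in $\R^{n+1}$, with constant coefficients, polynomial growth and $U^\pm\not\equiv0$. Its measures $\mu^\pm$ are both non-zero. Indeed, if $\mu^+=0$, then $U^+$ is a non-zero polynomial by Liouville's theorem, which forces $U^-=0$. The case $\mu^-=0$ is symmetric.

Fix $i$ so large that both $\mu^\pm$ charge $C_{\theta^{-i}}$. Along the sequence there are cubes $Q\supset C_{\theta^{-i}}$ of generation $I-i$ with $\delta(Q)\to0$, and $\hm^\pm(Q)$ are bounded above and below. Since $h_{i'}(Q)\to0$ for every $i'$, the measures $\mu^\pm$ are proportional on $C_{\theta^{-i}}$. As $i$ is arbitrary, $(U^+,c'U^-)$ is balanced for some $c'>0$.

Lemma \ref{global} gives a point $y$ and a radius $r_l$, both independent of $m$, such that the limit is as close as we wish on $C_{5Kr_l}(y)$ to a pair $(\alpha^+\ell^+,\alpha^-\ell^-)$ with $\ell(y)=0$. Then $\mu^+(C_{r_l/8}(y))>0$. For large $m$, this scale is good for the $m$-th pair at all points of $C_{r_l/4}(y)$. This is a contradiction.
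\end{proof}

\section{Martingales on random grids}\label{S5}

Tile $\R^{n+1}$ by cubes of generation $0$, and translate the tiling by a vector uniformly distributed in one of them. These cubes and their descendants form the random grid. We write $\mathbb E$ for expectation over the grid, and $Q_j=Q_j(\xi)$ for the cube of generation $j$ that contains $\xi$. We call $\xi$ \emph{$j$-central} if $C_{r_j}(\xi)\subset Q_j$. For fixed $\xi$ and $j$, this fails with probability at most $1/100$.

For a fixed grid, let $\cF_j$ be generated by the cubes of generation $j$, and let $E_j$ be conditional expectation on $\cF_j$ with respect to $\hm^+$. A non-negative function $\Gamma$ of $\xi$ and the grid is an \emph{error} if $\mathbb E\Gamma<\infty$ for $\hm^+$-a.e.\ $\xi$. The letter $\Gamma$ always denotes an error, and inequalities containing it hold for all $k$ simultaneously.

\begin{lemma}\label{ville}
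Fix $i\ge1$. If $Z_j\ge0$ is $\cF_{j+i}$-measurable and $E_jZ_j\le1$, then $\sum_{j<k}\log Z_j\le\Gamma$. In particular, if $X_j\in[0,1]$ is $\cF_{j+i}$-measurable, then
\begin{equation}\label{levy}
\sum_{j<k}E_jX_j\le2\sum_{j<k}X_j+\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
In each residue class modulo $i$, the partial products of the $Z_j$ form a non-negative supermartingale. Their supremum exceeds $e^s$ on a proportion at most $e^{-s}$ of each cube of generation $0$. So $\sup_k\sum_{j<k}\log Z_j$ has $\hm^+$-average at most $i$ on that cube, and Fubini's theorem applies. For \eqref{levy}, a form of L\'evy's conditional Borel--Cantelli lemma, take $Z_j=\exp(\frac12E_jX_j-X_j)$.
\end{proof}

For a cube $Q$ of generation $j$ with center $z_Q$, put $P_Q=P_{j-1}(z_Q)$ and
\[
\ve(Q)=\sup_{\overline Q}\ve_{j-1},\qquad
b(Q)=\frac12\sum_\pm\fint_Q\frac{\dist(\cdot,P_Q)^2}{r_{j-1}^2}\,d\hm^\pm\le1 .
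\]
Averages over null sets are taken to be zero. By \eqref{robust},
\begin{equation}\label{cubeeps}
\ve_{j-1}(\xi)\le\ve(Q_j)\lesssim\ve_{j-2}(\xi)+\ve_j(\xi).
\end{equation}
Let $R_j=\log(\hm^+(Q_j)/\hm^-(Q_j))$, and let $p_j,q_j$ be the values of $p,q$ for $Q_{j+3}$ as a descendant of $Q_j$.

\begin{lemma}\label{grid}
Let $C_1\ge1$ and $A\ge6$. Whenever $R_k<\infty$,
\begin{gather}
\sum_{j<k}\Big(h_1(Q_j)^2+\delta(Q_j)^2+(|R_{j+1}-R_j|-2)^+\Big)\lesssim R_k^++\Gamma,\label{g1}\\
\sum_{j<k}b(Q_j)\lesssim\sum_{j\le k}\ve(Q_j)^2+R_k^++\Gamma,\label{g2}\\
\sum_{j\le k-3}\Big(\log\frac1{p_j}-A\Big)^+1_{\{\min(p_j,q_j)\le C_1\ve(Q_j)^8\}}\lesssim e^{-A/2}\sum_{j\le k}\ve(Q_j)^2+R_k^++\Gamma.\label{g3}
\end{gather}
The implicit constant in \eqref{g3} depends on $C_1$ but not on $A$.
\end{lemma}

\begin{proof}
Let $Y_j=q(Q_{j+1})/p(Q_{j+1})$, computed relative to $Q_j$. Then $E_jY_j\le1$ and $E_j\sqrt{Y_j}=1-h_1(Q_j)^2/2$. If $R_k<\infty$, then $Y_j=e^{R_j-R_{j+1}}$ for $j<k$. Apply Lemma \ref{ville} to
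\[
\sqrt{Y_j}\,e^{h_1(Q_j)^2/2}\qquad\text{and to}\qquad \frac{1+Y_j}2=\sqrt{Y_j}\cosh\frac{\log Y_j}2 .
\]
The quantity $(-R_0)^+\le\hm^-(Q_0)/\hm^+(Q_0)$ is an error, and $\log\cosh(y/2)\ge(|y|-2)^+/2$. This bounds the first and third terms of \eqref{g1}.

The triangle inequality in $\ell^2$ gives $h_i(Q_j)^2\le2h_1(Q_j)^2+2E_jh_{i-1}(Q_{j+1})^2$, where $h_0=0$. Hence
\[
\delta(Q_j)^2\le h_1(Q_j)^2+\tfrac14E_j\delta(Q_{j+1})^2 .
\]
Summing, applying \eqref{levy} and absorbing the last term completes the proof of \eqref{g1}.

If $Q'$ is a child of a cube $Q$ of generation $j$, then Lemma \ref{flat}(c) gives
\[
\dist(z,P_Q)\le\dist(z,P_{Q'})+Cr_j(\ve(Q)+\ve(Q')),\qquad z\in Q'.
\]
This is trivial when $\ve(Q)+\ve(Q')$ is not small. Square, average, and use $q\le2p+2(\sqrt p-\sqrt q)^2$. We obtain
\[
b(Q_j)\le4\theta^2E_jb(Q_{j+1})+C\big(\ve(Q_j)^2+E_j\ve(Q_{j+1})^2+h_1(Q_j)^2\big).
\]
Now \eqref{g2} follows from \eqref{levy} and \eqref{g1}.

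For \eqref{g3}, let $Y_j'=(\log(1/p_j)-A)^+1_{\{p_j\le C_1\ve(Q_j)^4\}}$. A cube has boundedly many descendants three generations down, so
\[
E_je^{Y_j'/2}\le1+Ce^{-A/2}\ve(Q_j)^2 .
\]
Lemma \ref{ville} then bounds $\sum Y_j'$. In the remaining terms, $p_j>C_1\ve(Q_j)^4$, so $q_j\le C_1\ve(Q_j)^8\le p_j^2$. Then $\log(1/p_j)\le R_{j+3}-R_j$, and \eqref{g1} applies because $A\ge6$.
\end{proof}

We return to quantities centered at $\xi$ by choosing the grid well. Fix finitely many errors, and a point $\xi$ at which their expectations are finite. There is $C_\xi$ such that they are all at most $C_\xi$ with probability $9/10$. Markov's inequality then gives the following principle.

\medskip
\noindent$(\ast)$ \emph{Given $k$ and weights $w_1,\dots,w_k\ge0$, there is a grid for which the errors are at most $C_\xi$, the point $\xi$ is $k$-central, and the indices $j$ such that $\xi$ is $(j-1)$-, $j$- and $(j+2)$-central carry at least half of $\sum w_j$.}
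\medskip

Allowing $C_\xi\ge1$ to increase from line to line, put
\[
S_k=\sum_{j\le k}\ve_j^2,\qquad
B_k=\log^+\frac{\hm^+(C_{Kr_k}(\xi))}{\hm^-(C_{r_k}(\xi))}+\sum_{j\le k}\osc_j^2+C_\xi .
\]
For a grid as in $(\ast)$ we have $R_k^+\le B_k$. Also $\sum_{j\le k}\ve(Q_j)^2\lesssim S_k+1$, by \eqref{cubeeps}.

\begin{proposition}\label{centered}
There is $A_0\ge6$ such that, for each $A\ge A_0$, for $\hm^+$-a.e.\ $\xi\in\supp\hm^-$ and all $k$,
\begin{gather}
\sum_{j<k}\delta_j^2\lesssim B_k,\qquad \sum_{j<k}b_j\lesssim S_k+B_k,\label{c1}\\
\sum_{j\le k-3}(d_j^+-A)^+\lesssim e^{-A/2}S_k+B_k,\label{c2}\\
\sum_{j\le k-5}(d_j^\pm-4A_0)^+\lesssim S_k+B_k.\label{c3}
\end{gather}
Only $C_\xi$ depends on $A$.
\end{proposition}

\begin{proof}
In each case we apply $(\ast)$ with the summands as weights. So it suffices to estimate the terms for which $\xi$ is $(j-1)$-, $j$- and $(j+2)$-central.

For these terms, $\delta_j\le\delta(Q_j)$. Also $b_j\lesssim b(Q_j)+\ve_{j-2}^2+\ve_j^2$, by Lemma \ref{flat}(a),(c) if $\ve_{j-2}+\ve_j$ is small, and trivially otherwise. So \eqref{c1} follows from \eqref{g1} and \eqref{g2}.

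For \eqref{c2}, note that $d_j^+\le\log(1/p_i)$ for both $i=j-1$ and $i=j$. By \eqref{g3}, it suffices to show that if $d_j^+>A_0$, then
\[
\min(p_i,q_i)\lesssim\ve(Q_i)^8\qquad\text{for }i=j-1\text{ or }i=j.
\]
By \eqref{cubeeps}, this is trivial unless $\ve_{j-2}$ and $\ve_{j-1}$ are both small. In that case normalize at $(\xi,j-2)$. By Lemma \ref{flat}(c), $P$ passes within $3r_{j-1}/4$ of $\xi$, so $\hm^\pm(Q_{j-1})\gtrsim1$. If $P$ passed within $r_{j+1}/2$ of $\xi$, Lemma \ref{flat}(a) would give $d_j^+\le A_0$ for a suitable $A_0$. So it does not. Lemma \ref{flat}(b) with $\rho=r_{j+1}/4$ now gives
\[
\min_\pm\hm^\pm(Q_{j+2})\lesssim\ve_{j-2}^8\le\ve(Q_{j-1})^8,
\]
which is the claim for $i=j-1$.

Finally,
\[
d_j^-\le\log\frac{\hm^-(Q_j)}{\hm^-(Q_{j+2})}\le d_{j-1}^++d_j^++d_{j+1}^++R_{j+2}-R_j .
\]
So \eqref{c3} follows from \eqref{c2} with $A=A_0$ and from \eqref{g1}.
\end{proof}

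\section{The square function and the densities}\label{S6}

\begin{proposition}\label{count}
For $\hm^+$-a.e.\ $\xi\in\supp\hm^-$ and all $k$, we have $S_k\lesssim B_k$.
\end{proposition}

\begin{proof}
Let $T$ be the sum of $\ve_j^2$ over the good $j\le k$, plus the number of $j<k$ such that exactly one of $j,j+1$ is good. Let $n_b$ be the number of bad $j\le k$. Then $\ve_0^2n_b\le S_k\le n_b+T$. Since $\ve_j\le1$, discarding boundedly many scales is harmless.

\emph{Step 1: good scales.} Let $A\ge A_0$. By Lemma \ref{improve}, and Lemma \ref{exit} applied with $2A+1$, every good $j$ satisfies
\[
\ve_{j+1}^2\le\tfrac12\ve_j^2+e_j,\qquad e_j:=C_A(\delta_j^2+\osc_j^2)+(d_j^+-A)^++(d_{j+1}^+-A)^+ .
\]
Consider a maximal run $a,\dots,b$ of good scales followed by a bad one. Then $e_b\ge\ve_0^2/2$. Summing the inequality and using $\ve_a\le\ve_{b+1}$ gives $\sum_a^b\ve_j^2\le2\sum_a^be_j$. An unfinished last run costs only an additional constant. By \eqref{c1} and \eqref{c2},
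\begin{equation}\label{T}
T\le C_AB_k+Ce^{-A/2}S_k .
\end{equation}
The constants in Steps 2 and 3 do not depend on $A$.

\emph{Step 2: growth of the Green functions at bad scales.} Put $\Delta_j=\sum_\pm\log(N_j^\pm/N_{j+1}^\pm)\ge0$ if $j+1$ is bad and $j<k-5$, and $\Delta_j=0$ otherwise. Suppose that $a$ is good and $a+1,\dots,b\le k-5$ are bad. Lemma \ref{flat} and \eqref{sub} give, respectively,
\[
N_a^\pm\lesssim r_a^{1-n/2}\hm^\pm(C_{r_a}(\xi)),\qquad N_b^\pm\gtrsim r_b^{1-n/2}\hm^\pm(C_{r_b}(\xi)).
\]
Hence $\sum_{a\le j<b}\Delta_j\lesssim\sum_{a\le j<b}(1+d_j^++d_j^-)$. An initial run of bad scales costs an additional $C_\xi$. By \eqref{c3}, $\sum_j\Delta_j\lesssim S_k+B_k$.

Call $I$ \emph{exceptional} if $\sum_{I-i\le j<I}\Delta_j>Ni$ for some $i\ge1$. By the weak $(1,1)$ maximal inequality, we can fix $N=N(n,\Lambda)$ so that there are at most $(S_k+B_k)/2$ exceptional indices. Let $m,c$ be given by Lemma \ref{renew} for this $N$.

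\emph{Step 3: bad scales.} Call $I\in[m+1,k-5]$ \emph{regular} if it is not exceptional, the scales $I-m-1,\dots,I$ are all bad, and $\delta_i+\osc_i\le1/m$ for $I-m\le i\le I$. By \eqref{c1}, the number of bad scales that are not regular is at most
\[
\tfrac12(S_k+B_k)+C(T+B_k).
\]

To count the regular ones, let $X_j$ be the indicator of the following event: $\ve(Q_j)\ge\ve_0$, and some $l\in[j,j+2m]$ is good for all points of $\overline{Q_{j+2m+1}}$. It is $\cF_{j+2m+1}$-measurable. Suppose that $I=j+m$ is regular and $\xi$ is $j$-central. Then $\ve(Q_j)\ge\ve_{j-1}\ge\ve_0$, and Lemma \ref{renew} applies. Every cube of generation $j+2m+1$ that meets $C_{r_l/8}(y)$ has its closure in $C_{r_l/4}(y)$. So $E_jX_j\ge c$ at $\xi$. By $(\ast)$ and \eqref{levy}, for a suitable grid, the number of regular scales is at most $C\sum_{j<k}X_j(\xi)+C_\xi$.

If $X_j(\xi)=1$, then $\ve_{j-2}+\ve_j\gtrsim1$ by \eqref{cubeeps}, and $[j,j+2m]$ contains a good scale. So $[j-2,j+2m]$ contains either both a good and a bad scale, or a good scale $i$ with $\ve_i\gtrsim1$. Therefore $\sum_{j<k}X_j(\xi)\lesssim T+1$.

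Altogether, $S_k\le n_b+T\le S_k/2+C(T+B_k)$. Insert \eqref{T} and fix $A$ large enough to absorb the term $e^{-A/2}S_k$.
\end{proof}

We turn to the densities. The logarithm of the density changes by $O(\ve_j)$ at a flat scale, so we need cancellation to obtain a bound by $\sum\ve_j^2$.

On $\R^{n-1}\times\R$, take a smooth $\chi\ge0$ of integral one that is radial in space, even in time, and positive exactly on $C_{1/2}$. Write $\chi_j(x,t)=r_j^{-n-1}\chi(x/r_j,t/r_j^2)$, and use the same notation for other kernels. Let $\psi=\chi_0*\chi_1*\chi_2*\cdots$. Then $\psi$ is smooth, supported in $C_{3/4}$, and bounded below on $C_\theta$. Extend $\chi$ and $\psi$ to $\R^n\times\R$ as functions of $(|x|,t)$; the extensions are smooth. For every admissible plane $P$ with surface measure $\sigma$,
\begin{equation}\label{semigroup}
\int\chi(z-y)\psi_1(y-z')\,d\sigma(y)=\psi(z-z'),\qquad z,z'\in P .
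\end{equation}
Moreover $\chi*\sigma$, $\psi*\sigma$ and $\psi_1*\sigma$ are all $1+O(\dist(\cdot,P)^2)$, since they are even across $P$. Put $\Theta_j^\pm=\psi_j*\hm^\pm(\xi)$, so that
\begin{equation}\label{Theta}
\hm^\pm(C_{r_{j+1}}(\xi))\lesssim r_j^{n+1}\Theta_j^\pm\lesssim\hm^\pm(C_{r_j}(\xi)).
\end{equation}

\begin{proposition}\label{density}
Fix $A>0$. For $\hm^+$-a.e.\ $\xi\in\supp\hm^-$ and all $k$,
\[
|\log\Theta_k^\pm|\lesssim_A\sum_{j\le k}\big(\ve_j^2+b_j+(d_j^\pm-A)^+\big)+C_\xi .
\]
\end{proposition}

\begin{proof}
Fix a sign, and write $\nu=\hm^\pm$, $\Theta_j=\Theta_j^\pm$ and $\mathcal E_j=\ve_{j-2}^2+\ve_j^2+o_j^2+b_j$.

\emph{Step 1: an antisymmetric expression for the increment.} Suppose that $\mathcal E_j$ is small. Normalize at $(\xi,j)$, and divide $\hm^\pm$ by $\lambda^\pm$. Then $\zeta=\nu-\sigma$ and $\hm^+-\sigma$ are $O(\ve_j)$ against smooth test functions. Let $f=\psi_1*\nu$ and $d=\dist(\cdot,P)$. On $C_1$,
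\[
f-1=\psi_1*\zeta+O(d^2),
\]
and $\psi_1*\zeta$ is $O(\ve_j)$ together with its derivatives. Hence
\[
\int\chi\,(f-1)\,d\hm^+=\int\chi\,(\psi_1*\zeta)\,d\sigma+O(\mathcal E_j).
\]
Let $H(z,z')$ be the left side of \eqref{semigroup} minus the right side, now for arbitrary $z,z'$. The last integral equals $\psi*\zeta(0)+\int H(0,\cdot)\,d\zeta$.

Let $z_0$ be the projection of $0$ onto $P$. The function $H(z_0,\cdot)$ is supported in $C_1$, vanishes on $P$ and is even across $P$. So $\int H(z_0,\cdot)\,d\zeta=O(b_j)$. The difference $H(0,\cdot)-H(z_0,\cdot)$ has $C^2$ norm $O(o_j)$, and contributes $O(o_j\ve_j)$. Therefore
\[
\int\chi\,(f-1)\,d\hm^+=\Theta_j-1+O(\mathcal E_j).
\]
Each of $\Theta_j$, $\Theta_{j+1}=f(0)$ and $\int\chi\,d\hm^+$ is $1+O(\mathcal E_j^{1/2})$. We conclude that
\begin{equation}\label{incr}
\log\frac{\Theta_{j+1}}{\Theta_j}=\int\chi(y)\big(f(0)-f(y)\big)\,d\hm^+(y)+O(\mathcal E_j).
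\end{equation}

\emph{Step 2: functions of mean zero.} Let $\kappa_j(v)$ be the probability that $z$ and $z+v$ lie in the same cube of generation $j$. It is even, Lipschitz at scale $r_j$, and at least $1/2$ on $\supp\chi_j$.

Let $Q$ be a cube of generation $j$. If $\ve(Q)$ is not small, put $a_Q=0$. Otherwise, Lemma \ref{flat}(a) at $(z_Q,j-1)$ approximates $\hm^+$ and $\nu$ by multiples $\lambda_Q\sigma_Q$ and $\lambda_Q'\sigma_Q$ of surface measure on $P_Q$. Put $g_Q=\psi_{j+1}*(\nu/\lambda_Q'-\sigma_Q)$ and
\[
a_Q(z)=\frac1{\lambda_Q}\int_Q\frac{\chi_j(z-y)}{\kappa_j(z-y)}\big(g_Q(z)-g_Q(y)\big)\,d\hm^+(y),\qquad z\in Q .
\]
By antisymmetry, $\int_Qa_Q\,d\hm^+=0$. Also $|a_Q|\lesssim\ve(Q)$, and $a_Q$ oscillates by at most $C\theta^i\ve(Q)$ on each descendant $i$ generations below $Q$.

It follows that $M_k=\sum_{j<k}E_ka_{Q_j}$ is a martingale, that it differs from $\sum_{j<k}a_{Q_j}(\xi)$ by $O(1)$, and that
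\[
|M_{k+1}-M_k|\le w_k:=C\sum_{j\le k}\theta^{k-j}\ve(Q_j).
\]
Here $w_k$ is $\cF_k$-measurable. By Hoeffding's lemma, Lemma \ref{ville} applies to $\exp(\pm(M_{k+1}-M_k)-w_k^2/2)$. Thus $|\sum_{j<k}a_{Q_j}(\xi)|\lesssim S_k+\Gamma$. Averaging over the grid,
\begin{equation}\label{atoms}
\Big|\sum_{j<k}\mathbb E\,a_{Q_j}(\xi)\Big|\lesssim S_k+C_\xi .
\end{equation}

\emph{Step 3: comparison.} Suppose that $\mathcal E_j$ is small, and use the normalization of Step 1. By \eqref{cubeeps} and Lemma \ref{flat}(c), for every grid the cube $Q=Q_j$ has $\ve(Q)$ small, and
\[
\lambda_Q,\lambda_Q'=1+O(\mathcal E_j^{1/2}),\qquad \dist(\cdot,P_Q)\le d+O(\mathcal E_j^{1/2})\ \text{ on }C_1 .
\]
Hence $g_Q(0)-g_Q(y)=f(0)-f(y)+O(\mathcal E_j+d(y)^2)$ on $C_1$. Since $\mathbb E1_{Q_j}(y)=\kappa_j(y)$, \eqref{incr} gives
\[
\log(\Theta_{j+1}/\Theta_j)=\mathbb E\,a_{Q_j}(\xi)+O(\mathcal E_j).
\]
If $\mathcal E_j$ is not small, then by \eqref{Theta} the same formula holds with an additional error $O((d_j^\pm-A)^++(d_{j+1}^\pm-A)^+)$, and constants depending on $A$. Sum over $j<k$, and use \eqref{atoms} and \eqref{offset}.
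\end{proof}

\section{Proofs of the main theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $M=\theta^{-7}$. If $s\le s'\le Cs$, then $\osc(\xi,s)\lesssim\osc(\xi,s')$, and likewise for $\ve$.

We first prove \eqref{main1}. For $s\in[r_{j+1},r_j]$, we claim that
\begin{equation}\label{compare}
\big(\ve^2+(\beta^\pm)^2+D^\pm\big)(\xi,s)\lesssim\ve_j^2+o_j^2+b_j+(d_{j-1}^\pm-4A_0)^++(d_j^\pm-4A_0)^+ .
\end{equation}
If $\ve_j+o_j$ is small, translate $P_j$ so that it passes through $\xi$ to bound $\ve$. By Lemma \ref{flat}(a), $\hm^\pm(C_s(\xi))\approx\hm^\pm(C_{r_j}(\xi))$, which bounds $\beta^\pm$. The doubling ratios are close to $2^{n+1}$, so $D^\pm=0$. If $\ve_j+o_j$ is not small, use $\ve,\beta^\pm\lesssim1$ and $D^\pm\le d_{j-1}^\pm+d_j^\pm$. This proves \eqref{compare}.

Choose $k$ with $r_{k+1}<r\le r_k$. By \eqref{compare}, \eqref{offset} and Propositions \ref{centered} and \ref{count},
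\[
J(\xi,Mr)\lesssim B_k\lesssim\log^+\frac{\hm^+(C_{Mr}(\xi))}{\hm^-(C_r(\xi))}+\mathcal O(\xi,r)+C_\xi .
\]
By differentiation, $\sup_{r<1}\hm^-(C_r(\xi))/\hm^+(C_r(\xi))<\infty$ for $\hm^+$-a.e.\ $\xi$. So $\log^+$ may be replaced by $\log$.

For \eqref{main2}, we bound each term in Proposition \ref{density}. First, $\ve_j\lesssim\ve(\xi,s)+\osc(\xi,s)$ for $s\in[4Kr_j,8Kr_j]$.

Second, telescope along the radii $2^{-i}s$ and average over $s\in[r_j,2r_j]$. This gives, for some $A=A(n,\Lambda)$,
\[
d_j^\pm\le A+C\int_{r_{j+1}/4}^{r_j}D^\pm(\xi,s)\,\frac{ds}s .
\]

Third, we claim that $b_j\lesssim\ve_j^2+\sum_\pm\beta^\pm(\xi,s)^2$ for $s\in[2r_j,4r_j]$. We may assume that $\ve_j$ is small and normalize. Fix a sign, let $\{\ell'=0\}$ be an optimal plane for $\beta=\beta^\pm(\xi,s)$, and let $\vp\in C_c^\infty(C_2)$ be a cutoff equal to $1$ on $C_1$. Let $\ell''$ be any affine function of $x$ with bounded coefficients. Cauchy--Schwarz and Lemma \ref{flat}(a) give $|\int\vp\,\ell'\ell''\,d\sigma|\lesssim\beta+\ve_j$. By duality, the restriction of $\ell'$ to $P$ has coefficients $O(\beta+\ve_j)$. Hence $|\ell|\le|\ell'|+C(\beta+\ve_j)$ on $C_1$, and the claim follows.

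Now choose $k$ with $r_k\le Mr<r_{k-1}$. The three bounds and Proposition \ref{density} give
\[
|\log\Theta_k^\pm|+|\log\Theta_{k-2}^\pm|\lesssim J(\xi,r)+\mathcal O(\xi,r)+C_\xi .
\]
By \eqref{Theta}, $\Theta_k^\pm\lesssim r^{-n-1}\hm^\pm(C_{Mr}(\xi))\lesssim\Theta_{k-2}^\pm$, and \eqref{main2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\xi\in G$ with $\mathcal O(\xi,0)<\infty$. Then $\ve(\xi,r)+\osc(\xi,r)\to0$. So $\ve_j\to0$, and $o_j\to0$ by \eqref{offset}. By Lemma \ref{flat}(a), all tangent measures of $\hm^\pm$ at $\xi$ are flat as claimed, and $D^\pm(\xi,r)=0$ for small $r$. Thus $J(\xi,0)<\infty$. By \eqref{main2}, both measures satisfy the density bounds at $\hm^+$-a.e.\ $\xi\in G$. By symmetry, they do so at $\hm^-$-a.e.\ $\xi\in G$ as well. Differentiation gives mutual absolute continuity on $G$.

Suppose that the measures are not mutually singular on $F\setminus G$. Then $\hm^-(C_r(\xi))/\hm^+(C_r(\xi))$ has a positive limit on a subset of $F\setminus G$ of positive $\hm^+$ measure. At $\hm^+$-a.e.\ point,
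\[
\liminf_{r\to0}\hm^+(C_{Mr}(\xi))/\hm^+(C_r(\xi))<\infty,
\]
since otherwise $\hm^+(C_r(\xi))=o(r^{n+2})$, which happens only on an $\hm^+$-null set. By \eqref{main1}, $J(\xi,0)<\infty$ at almost every point of that subset. This contradicts the definition of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $M'>1$. A covering argument shows that the points of $C_1(0)$ with $\hm^+(C_{M'2^{-j}}(\xi))>j^2\hm^+(C_{2^{-j}}(\xi))$ have $\hm^+$ measure $O(j^{-2})$. By the Borel--Cantelli lemma,
\begin{equation}\label{BC}
\log\frac{\hm^+(C_{M'r}(\xi))}{\hm^+(C_r(\xi))}=o\Big(\log\frac1r\Big)\qquad\text{for $\hm^+$-a.e. }\xi .
\end{equation}
If $\xi\notin\supp\hm^-$, there is nothing to prove. If $\osc(\xi,r)\to0$, then $\mathcal O(\xi,r)=o(\log(1/r))$. Combine \eqref{main2} at radius $Mr$ with \eqref{main1} and \eqref{BC}, and divide by $\log(1/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
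We may assume that $\xi$ lies in all three supports. Let $\ve^{12},\ve^{13}$ be the numbers $\ve(\xi,s)$ for the pairs $(u^1,u^2)$ and $(u^1,u^3)$. Suppose that both are small. Then the two half-cylinders on most of which $u^1>0$ nearly coincide. So $u^2$ and $u^3$ are both positive on most of the opposite half-cylinder, which is impossible. Hence $\ve^{12}+\ve^{13}\ge c(n)$ at every scale. Add the inequalities \eqref{main1} for the two pairs, and use \eqref{BC}.
\end{proof}

\begin{remark}
The theorem of \cite{MP} has a last assertion, which is also recovered. Suppose that the Green functions vanish at the boundary at a uniform H\"older rate, as they do under the time-forwards capacity density condition of \cite{MP}. Let $\ve_j(\xi)\to0$, normalize, and fix $\tau>0$. For large $j$, the set $\{\pm\ell\ge\tau\}\cap C_1$ lies in $\Omega^\pm$. Otherwise $u^\pm\le\tau/4$ on a cylinder of fixed size on which $\ell^\pm\ge\tau/2$, contradicting $\ve_j\to0$. So both boundaries are bilaterally approximated by admissible planes at almost every point of $G$.
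\end{remark}

\begin{remark}\label{Rosc}
Caffarelli, Fabes and Kenig \cite{CFK} constructed a uniformly elliptic operator with continuous coefficients in a half-plane whose elliptic measure is singular with respect to length. Its Green function and the mirror image of that function, extended to be constant in the other variables, form a pair. This pair has $\hm^+=\hm^-$ and infinite density almost everywhere. So \eqref{main1} and \eqref{main2} cannot both hold for pairs without the term $\mathcal O$. The exponent $2$ in $\mathcal O$ matches the square Dini threshold of \cite{FJK}.
\end{remark}

\begin{thebibliography}{AMTV}
\bibitem[Ar]{Ar} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa 22 (1968).
\bibitem[AM]{AM} J. Azzam and M. Mourgoglou, \emph{Tangent measures of elliptic measure and applications}, Anal. PDE 12 (2019).
\bibitem[AMT]{AMT} J. Azzam, M. Mourgoglou and X. Tolsa, \emph{Mutual absolute continuity of interior and exterior harmonic measure implies rectifiability}, Comm. Pure Appl. Math. 70 (2017).
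\bibitem[AMT2]{AMT2} J. Azzam, M. Mourgoglou and X. Tolsa, \emph{A two-phase free boundary problem for harmonic measure and uniform rectifiability}, arXiv:1710.10111.
\bibitem[AMTV]{AMTV} J. Azzam, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{On a two-phase problem for harmonic measure in general domains}, Amer. J. Math. 141 (2019).
\bibitem[ATT]{ATT} J. Azzam, X. Tolsa and T. Toro, \emph{Characterization of rectifiable measures in terms of $\alpha$-numbers}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem[BCGJ]{BCGJ} C. Bishop, L. Carleson, J. Garnett and P. Jones, \emph{Harmonic measures supported on curves}, Pacific J. Math. 138 (1989).
\bibitem[BEFS]{BEFS} S. Bortz, M. Egert, S. Ferris and O. Saari, \emph{The parabolic Dini-$\beta$ condition and absolute continuity of surface and caloric measure}, arXiv:2608.23240.
\bibitem[BGHH]{BGHH} S. Bortz, A. Gurung, P. Hidalgo-Palencia and M. Hyde, \emph{Characterization of parabolic rectifiability in terms of Jones' square function}, arXiv:2611.22866.
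\bibitem[BE]{BE} H. Br\'ezis and L. C. Evans, \emph{A variational inequality approach to the Bellman--Dirichlet equation for two elliptic operators}, Arch. Rational Mech. Anal. 71 (1979).
\bibitem[CC]{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.
\bibitem[CDS]{CDS} L. Caffarelli, D. De Silva and O. Savin, \emph{Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D}, arXiv:1604.04499.
\bibitem[CFK]{CFK} L. Caffarelli, E. Fabes and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. 30 (1981).
\bibitem[Do]{Do} J. L. Doob, \emph{Classical potential theory and its probabilistic counterpart}, Springer, 1984.
\bibitem[FJK]{FJK} E. Fabes, D. Jerison and C. Kenig, \emph{Necessary and sufficient conditions for absolute continuity of elliptic-harmonic measure}, Ann. of Math. 119 (1984).
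\bibitem[FTV]{FTV} I. Fleschler, X. Tolsa and M. Villa, \emph{Faber--Krahn inequalities, the Alt--Caffarelli--Friedman formula, and Carleson's $\varepsilon^2$ conjecture in higher dimensions}, arXiv:2306.06187.
\bibitem[GS]{GS} M. Goering and A. Skorobogatova, \emph{On the geometric properties of multi-operator two-phase elliptic measure}, arXiv:2509.04189.
\bibitem[It]{It} T. Itoh, \emph{The Besicovitch covering theorem for parabolic balls in Euclidean space}, Hiroshima Math. J. 48 (2018).
\bibitem[KLS]{KLS} Yu. Kabanov, R. Liptser and A. Shiryaev, \emph{On the question of absolute continuity and singularity of probability measures}, Mat. Sb. 104 (1977).
\bibitem[KPT]{KPT} C. Kenig, D. Preiss and T. Toro, \emph{Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions}, J. Amer. Math. Soc. 22 (2009).
\bibitem[KS]{KS} D. Kriventsov and M. Soria-Carro, \emph{A parabolic free transmission problem: flat free boundaries are smooth}, arXiv:2402.16805.
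\bibitem[Li]{Li} G. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem[MP]{MP} M. Mourgoglou and C. Puliatti, \emph{Blow-ups of caloric measure in time varying domains and applications to two-phase problems}, arXiv:2008.06968.
\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).
\bibitem[PT]{PT} M. Prats and X. Tolsa, \emph{The two-phase problem for harmonic measure in VMO}, arXiv:1904.00751.
\bibitem[Pr]{Pr} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987).
\bibitem[Si]{Si} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987).
\bibitem[Ts]{Ts} B. Tsirelson, \emph{Triple points: from non-Brownian filtrations to harmonic measures}, Geom. Funct. Anal. 7 (1997).
\end{thebibliography}

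\end{document}
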